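\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Aut{\operatorname{Aut}}
\def\Frac{\operatorname{Frac}}
\def\Spec{\operatorname{Spec}}
\def\alg{\operatorname{alg}}
\def\ord{\operatorname{ord}}
\def\dv{\operatorname{div}}
\def\lc{\operatorname{lc}}
\def\ad{\operatorname{ad}}
\def\ML{\operatorname{ML}}
\def\trdeg{\operatorname{tr.deg}}
\def\dist{\operatorname{dist}}
\def\mult{\operatorname{mult}}
\def\ZZ{{\mathbb Z}}
\def\K{{\mathbb K}}
\def\G{{\mathbb G}}
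\def\A{{\mathbb A}}
\def\PP{{\mathbb P}}
\def\OO{{\mathcal O}}
\def\U{{\mathcal U}}
\def\D{{\mathcal D}}
\def\N{{\mathcal N}}
\def\W{{\mathcal W}}
\def\F{{\mathcal F}}
\newcommand{\name}[1]{\textsc{#1\/}}

\begin{document}

\title[When is the automorphism group algebraically generated?]{When is the automorphism group of an affine variety algebraically generated?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an affine variety of dimension $n\ge3$ with two non-equivalent $\mathbb G_a$-actions that have $n-2$ algebraically independent common invariants. We prove that $\mathrm{Aut}(X)$ retracts onto a free subgroup of the neutral component $\mathrm{Aut}^\circ(X)$, whose rank is the cardinality of the base field. Hence $\mathrm{Aut}^\circ(X)$ is not generated by algebraic subgroups. For several classes of varieties, among them all threefolds with non-trivial Makar-Limanov invariant, it follows that $\mathrm{Aut}^\circ(X)$ is generated by algebraic subgroups if and only if it is nested.
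\end{abstract}

\maketitle

\section{Introduction}

The automorphism group of the affine plane is infinite-dimensional. Nevertheless, by the theorem of \name{Jung} and \name{van der Kulk}, it is generated by its algebraic subgroups. For an arbitrary affine variety $X$ the group $\Aut(X)$ is an ind-group in the sense of \name{Shafarevich}, see \cite[Section 5]{FK}. Most of what is known about its neutral component $\Aut^\circ(X)$ comes from algebraic subgroups, so one would like to know how much of $\Aut^\circ(X)$ they generate.

We work over an algebraically closed field $\K$ of characteristic zero, and $X$ is an irreducible affine variety of dimension $n$. We write $\Aut_{\alg}(X)$ for the subgroup generated by the connected algebraic subgroups of $\Aut(X)$, and $\U(X)$ for the subgroup generated by the $\G_a$-actions. The ring $\ML(X)=\OO(X)^{\U(X)}$ is the \emph{Makar-Limanov invariant}. An automorphism is \emph{algebraic} if it lies in an algebraic subgroup, and an ind-group is \emph{nested} if it is a direct limit of algebraic subgroups. Two non-trivial $\G_a$-actions are \emph{equivalent} if they have the same invariants.

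\name{Perepechko} and \name{Regeta} \cite[Theorem 1.3]{PR} showed that $\Aut_{\alg}(X)$ is nested exactly when $\U(X)$ is abelian, and conjectured the same for $\Aut^\circ(X)$. The conjecture was recently proved by \name{Perepechko} \cite{Per}, who showed that $\Aut^\circ(X)=\Aut_{\alg}(X)$ whenever $\U(X)$ is abelian. This leaves the following question.

\begin{question}\label{q:main}
Assume that $\U(X)$ is not abelian. How far is $\Aut^\circ(X)$ from $\Aut_{\alg}(X)$?
\end{question}

For surfaces the answer depends on $X$. The two groups coincide for $\A^2$, whereas \name{Blanc} and \name{Dubouloz} \cite{BD} found surfaces over uncountable fields with a \emph{huge} automorphism group: its quotient by the subgroup generated by all algebraic subgroups contains a free group of uncountable rank. Their proof uses the factorization of birational maps of surfaces. In dimension three, \name{Shestakov} and \name{Umirbaev} \cite{SU} proved that the Nagata automorphism of $\A^3$ is not tame. That automorphism is unipotent, so this does not decide Question~\ref{q:main} for $\A^3$.

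We consider the following condition, which involves no assumption on the singularities or the rationality of $X$.
\begin{equation}\tag{$*$}\label{star}
\parbox{0.85\textwidth}{There are two non-equivalent $\G_a$-actions on $X$ whose common invariants in $\OO(X)$ form a ring of transcendence degree $n-2$.}
\end{equation}
For instance, any two non-equivalent commuting $\G_a$-actions have this property. By an \emph{algebraic subset} of $\Aut(X)$ we mean a closed subset of one term of the ind-filtration, that is, a closed set of automorphisms of bounded degree.

\begin{theorem}\label{main}
Assume that $n\ge3$ and that $X$ satisfies \eqref{star}. Let $V\subset\Aut(X)$ be an algebraic subset. Then there are a free subgroup $\F\subset\Aut^\circ(X)$ of rank $|\K|$ and a homomorphism
\[\Phi\colon\Aut(X)\to\F\]
which is the identity on $\F$ and whose kernel contains $V$ and all algebraic elements. In particular, every group of cardinality at most $|\K|$ is a quotient of $\Aut^\circ(X)/\Aut_{\alg}(X)$.
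\end{theorem}

Thus, from dimension three on, the phenomenon of \cite{BD} is forced by two suitable $\G_a$-actions. For several classes of varieties we obtain a converse to the theorem of \cite{Per}.

\begin{theorem}\label{equiv}
Let $n\ge3$. Assume that $\trdeg\ML(X)\ge n-2$ (for a threefold this means $\ML(X)\neq\K$), or that $X\cong Y\times\A^1$, or that $X$ is a normal toric variety. Then the following conditions are equivalent:
\begin{enumerate}[(1)]
\item $\U(X)$ is abelian;
\item $\Aut^\circ(X)$ is nested;
\item $\Aut^\circ(X)=\Aut_{\alg}(X)$;
\item $\Aut^\circ(X)$ is generated by its algebraic elements and an algebraic subset;
\item the abstract group $\Aut^\circ(X)$ has no non-trivial homomorphism to $\ZZ$.
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem~\ref{main} also applies to every affine variety of dimension at least $3$ with a faithful action of a semisimple group of rank at least $2$, see Theorem~\ref{th:geom}. In the special case $X=\A^n$, $n\ge3$, it shows that affine and exponential automorphisms do not generate $\Aut(\A^n)$, cf.\ \cite[Problem 2.1]{Po}.
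\end{remark}

Let us describe the proof. The group $\Aut(X)$ acts on a convex set $\D$ of degree functions. Let $B$ be the ring of invariants of the first action in \eqref{star}, and $R\subset B$ the ring of common invariants. We look at degree functions for which $R$ contains the functions of lowest degree and $B$ contains the next ones. Such a degree function determines $R$, $B$, and an approximate section of the $\A^1$-fibration defined by $B$. For a section with many poles, these degree functions form a wall in $\D$ (Section~\ref{sec:walls}). The homomorphism $\Phi$ records the walls crossed by a path from a base point to its translate. In Section~\ref{sec:auto} we construct automorphisms that cross exactly one wall. No generators of $\Aut(X)$ are needed.

Several ideas come from earlier work. The model for Theorem~\ref{main} is the construction of free quotients of $\mathrm{SL}_2(R[x])$ modulo unipotent elements by \name{Grunewald}, \name{Mennicke} and \name{Vaserstein} \cite{GMV} and by \name{Krsti\'c} and \name{McCool} \cite{KM}. Homomorphisms that count only features of large complexity were introduced for Cremona groups by \name{Blanc}, \name{Lamy} and \name{Zimmermann} \cite{BLZ}. \name{Lamy} and \name{Przytycki} \cite{LP} studied the tame group through its action on a space of valuations. Estimating degrees of derivatives by differential forms, as in Lemma~\ref{lem:cov}, goes back to \cite{SU} and \name{Kuroda} \cite{Ku}.

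Our argument needs all $n-2$ common invariants, and we leave the following open.

\begin{question}
Does Theorem~\ref{main} hold for $n\ge4$ if the two non-equivalent $\G_a$-actions are only assumed to have one non-constant common invariant?
\end{question}

\section{Preliminaries}

\subsection{Derivations and group actions}
Let $A_0=\OO(X)$, let $A$ be its integral closure, and let $\tilde X=\Spec A$. Automorphisms and $\G_a$-actions lift to $\tilde X$. We regard $\Aut(X)$ as a subgroup of $G=\Aut_\K(A)$, acting on the left on functions and differential forms. Prime divisors $E$ and the symbol $\dv$ refer to $\tilde X$ unless stated otherwise. The group $G$ acts on prime divisors by $\ord_{hE}(hf)=\ord_E(f)$.

Non-trivial $\G_a$-actions correspond to non-zero locally nilpotent derivations, which we call LNDs. We use the following facts from \cite[Chapter 1]{Fr}. The kernel of an LND $\xi$ of $A$ is algebraically closed in $A$ and has transcendence degree $n-1$. There is an $s\in A$ with $0\ne\xi s\in\ker\xi$, and then $A[1/\xi s]=(\ker\xi)[1/\xi s][s]$. The degree in $s$ does not depend on the choice of $s$ and is denoted by $\deg_\xi$. Equivalent LNDs commute, and $\U(X)$ is abelian if and only if all LNDs of $A_0$ are equivalent \cite[Lemma 2.2]{PR}.

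\subsection{Degree functions}
For $\kappa\ge0$, a \emph{form of weight $\kappa$} is a non-zero element $\Omega$ of $(\Omega^n_{\K(X)/\K})^{\otimes\kappa}$. It is \emph{regular} if $\ord_E\Omega\ge0$ for all prime divisors $E$ of $\tilde X$. The regular forms of weight $0$ are the non-zero elements of $A$.

A \emph{place} is a function $\nu=-\ord_D$ on $\K(X)^\times$, where $D$ is a prime divisor on some normal variety birational to $X$. For a form of weight $\kappa$ we put $\nu(\Omega)=-\ord_D\Omega-\kappa$. A wedge product of logarithmic differentials has at most a simple pole along $D$. Hence, for algebraically independent $f_1,\dots,f_n$,
\begin{equation}\label{eq:wedge}
\nu(df_1\wedge\dots\wedge df_n)\le\nu(f_1)+\dots+\nu(f_n).
\end{equation}
We consider finite formal sums $w=\sum m_\nu\nu$ of places with real coefficients $m_\nu\ge0$, and evaluate them on forms by linearity. Then $w(\Omega_1\Omega_2)=w(\Omega_1)+w(\Omega_2)$. The group $G$ acts by $(hw)(h\Omega)=w(\Omega)$.

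Fix a closed embedding of $\tilde X$ in an affine space. Let $\bar X$ be the normalization of its projective closure, $\mathcal H$ the hyperplane class, and $D_1,\dots,D_{N_0}$ the boundary divisors of $\bar X$. Put $w_0=-\sum_i(\mathcal H^{n-1}\cdot D_i)\ord_{D_i}$. The divisor on $\bar X$ of a form of weight $\kappa$ has class $\kappa K_{\bar X}$, so
\begin{equation}\label{eq:w0}
w_0(\Omega)=\sum_{E\subset\tilde X}\ord_E(\Omega)\deg E-\kappa\,\Big(K_{\bar X}+\sum_iD_i\Big)\cdot\mathcal H^{n-1}.
\end{equation}
For an LND $\xi$ of $A$, the function $\deg_\xi$ is a place. It is given by the divisor at infinity of a cylinder $Z\times\A^1\subset\tilde X$.

\begin{definition}
Let $\D$ be the set of finite sums $\sum\lambda_i\,h_iw_0+\sum\mu_j\deg_{\xi_j}$, where $h_i\in G$, the $\xi_j$ are LNDs of $A$, $\lambda_i,\mu_j\ge0$, and $\sum\lambda_i=1$. This set is convex and $G$-stable.
\end{definition}

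\begin{lemma}\label{lem:D}
\begin{enumerate}[(1)]
\item There is an integer $C_0\ge0$ such that $w(\Omega)\ge-\kappa C_0$ for all $w\in\D$ and all regular forms $\Omega$ of weight $\kappa$. In particular, $w\ge0$ on $A\setminus0$.
\item For each $w\in\D$ there is a $c\ge1$ with $c^{-1}w_0\le w\le cw_0$ on $A\setminus 0$.
\item Let $r\in A\setminus\K$ and $P=\prod_{i=1}^N(r-c_i)$, where the $c_i\in\K$ are distinct and $N\ge N_0$. Then $w(P)\ge\frac12(N-N_0)(w(r)+1)$ for all $w\in\D$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For $w_0$, and hence for its translates, this follows from \eqref{eq:w0}. On a cylinder $Z\times\A^1$ with coordinate $s$, a regular form equals $p(s)(\Omega_Z\wedge ds)^\kappa$, where $\Omega_Z$ is a rational top form on $Z$ and $p\in\K(Z)[s]$. So $\deg_\xi\Omega=\deg p+\kappa\ge0$.

(2) By B\'ezout's inequality, $\deg(h^{-1}E)\le c_h\deg E$ for all $E$, with $c_h$ depending only on $h$. So $hw_0\le c_hw_0$ on $A\setminus0$ by \eqref{eq:w0}. Applying this to $h^{-1}$ gives the opposite bound. Next, $\deg_\xi f$ is the number of zeros of $f$, with multiplicities, on a general orbit of $\xi$. This orbit is a curve of degree at most some $c_\xi$, and it meets the components of $\dv f$ transversally. Hence $\deg_\xi f\le c_\xi w_0(f)$.

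(3) Write $w_0=\sum m_\nu\nu$ and put $k=\sum m_\nu\max(\nu(r),0)$. Then $k\ge w_0(r)$, and $k\ge1$ because $r$ has a pole on $\bar X$. For each $\nu$, the equality $\nu(r-c)=\max(\nu(r),0)$ fails for at most one $c\in\K$. So $w_0(P)\ge(N-N_0)k$. This proves the claim for $w_0$ and every $r$, hence for the translates of $w_0$. Finally, $\deg_\xi P=N\deg_\xi r$.
\end{proof}

We equip $\D$ with the $G$-invariant pseudometric
\[\dist(w,\hat w)=\inf\{\log c\mid c\ge1,\ c^{-1}w\le\hat w\le cw\text{ on }A\setminus0\}.\]
By Lemma~\ref{lem:D}(2), the homotopy $(w,x)\mapsto(1-x)w+xw_0$ is continuous. So $\D$ is contractible.

\subsection{Adapted coordinates}
From here to the end of Section~\ref{sec:auto} we assume that $n\ge3$ and that \eqref{star} holds. Let $\partial_0$ and $\delta$ be the two LNDs. They preserve both $A_0$ and $A$. Taking kernels in $A$, put
\[B=\ker\partial_0,\qquad R=B\cap\ker\delta,\qquad L=\Frac R.\]
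The ring $R$ is algebraically closed in $A$ and has transcendence degree $n-2$. Since $A$ is normal, $L$ is algebraically closed in $\K(X)$. After multiplying $\delta$ by an element of $(A_0\cap\ker\delta)\setminus B$, we may assume that $\delta(A)\cap B=0$.

\begin{lemma}\label{lem:coord}
\begin{enumerate}[(1)]
\item There is a $y\in B$ with $LB=L[y]$.
\item There is an LND $\partial$ of $A$ with kernel $B$ such that, for $c\in L(y)$, the derivation $c\partial$ preserves $LA$ if and only if $c\in L[y]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) This is well known; we recall the argument. Let $C$ be the smooth projective curve over $L$ with function field $\Frac B$. It is geometrically irreducible. We have $A\subset Q[x]$, where $Q=\Frac\ker\delta$, and the elements of $B\setminus R$ are non-constant polynomials in $x$. This gives a dominant morphism $\PP^1_Q\to C_Q$, and all poles of elements of $B$ lie at the image of $\infty$. So $C$ has genus $0$, and these poles lie at a single $L$-rational point. Hence $B\subset L[y]$ for a generator $y$ of $\Frac B$ over $L$. The ring $LB$ is normal and $L[y]$ is integral over it, so they are equal. Multiplying $y$ by an element of $R$, we get $y\in B$.

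(2) Take $s\in A$ with $0\ne\partial_0s\in B$. The set of $c\in L(y)$ such that $c\partial_0$ preserves $LA$ is a non-zero $L[y]$-submodule of $(\partial_0s)^{-1}L[y]$. Let $c_0$ generate it. Take $\partial=r_0c_0\partial_0$, where $r_0\in R\setminus0$ is chosen so that $\partial$ preserves $A$.
\end{proof}

For $p\in L(y)$ we write $\deg p$ for the degree in $y$ and $p'$ for $dp/dy$. For $p\in L[y]$ we write $\lc(p)\in L$ for the leading coefficient. Fix $s\in A$ with $q:=\partial s\in B\setminus0$, and put $t=s/q$ and $m=\deg q$. Then $A\subset L(y)[t]$ and $\partial=\partial/\partial t$. If $f=\sum_{i=0}^jf_it^i\in A$ has degree $j$ in $t$, then Taylor's formula $i!f_i=\sum_k(-t)^k\partial^{i+k}f/k!$ gives
\begin{equation}\label{eq:coeff}
f_j=\partial^jf/j!\in B,\qquad q^{j}f_i\in B\quad\text{for all }i.
\end{equation}
Fix a transcendence basis $z_1,\dots,z_{n-2}\in R$ of $L$. Put $dz=dz_1\wedge\dots\wedge dz_{n-2}$ and $\omega=dz\wedge dy\wedge dt$. Then
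\begin{equation}\label{eq:jac}
dz\wedge dp\wedge df=p'\cdot\partial f\cdot\omega\qquad\text{for }p\in L(y),\ f\in\K(X).
\end{equation}
In particular, $q\omega=dz\wedge dy\wedge ds$ is regular.

Let $J=\{h\in G\mid hR=R,\ hB=B\}$. Each $h\in J$ preserves $L$, $L[y]$ and $L(y)[t]$, and
\begin{equation}\label{eq:J}
h(y)=\alpha y+\beta,\quad h(t)=\gamma t+\tau,\qquad \alpha,\gamma\in L^\times,\ \beta\in L,\ \tau\in L(y).
\end{equation}
To see that $\gamma\in L^\times$, note that $h\partial h^{-1}=\gamma^{-1}\partial$ preserves $A$. So $\gamma^{-1}\in L[y]$ by Lemma~\ref{lem:coord}(2). The same argument for $h^{-1}$ gives $\gamma\in L[y]$.

A prime divisor is \emph{vertical} if a non-zero element of $R$ vanishes on it, and \emph{horizontal} otherwise. Elements of $L[y]$ have no horizontal poles. Let $\Sigma$ be the finite set of components of $\dv\omega$, $\dv q$ and $\dv\lc(q)$. A prime divisor is \emph{good} if it is vertical and not in $\Sigma$.

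\begin{lemma}\label{lem:good}
Let $E$ be a good divisor.
\begin{enumerate}[(1)]
\item We have $\ord_E(\sum c_iy^i)=\min_i\ord_E c_i$ for $c_i\in L$.
\item Let $h\in J$ be as in \eqref{eq:J}, with $h^{-1}E$ good. Then $\ord_E\alpha=0$, $\ord_E\beta\ge0$, $\ord_E\gamma\le0$, and the coefficients of the polynomial part of $\tau$ are regular along $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The form $dz\wedge dy\wedge ds$ does not vanish along $E$. So the restrictions of $z_1,\dots,z_{n-2},y,s$ to $E$ generate a field of transcendence degree $n-1$. The valuation $\ord_E$ is non-trivial on $L$, so its residue field on $L$ has transcendence degree at most $n-3$. Hence $y|_E$ is transcendental over that residue field.

(2) Apply (1) to $E$ and to $h^{-1}E$. From $\ord_E(\alpha y+\beta)=\ord_{h^{-1}E}(y)=0$ we get $\ord_E\beta\ge0$. Then $\ord_E(\alpha y)=\ord_{h^{-1}E}(y-h^{-1}\beta)=0$. Since $\gamma^{-1}q=h\partial h^{-1}(s)\in A$, we have $\ord_E\gamma\le0$. The coefficients of the polynomials $q$ and $h(q)$ are regular along $E$, and their leading coefficients are units along $E$. By \eqref{eq:coeff} for $f=h(s)$, we have $q\,h(q)\,\tau\in B$. Euclidean division by $q\,h(q)$ gives the last claim.
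\end{proof}

Let $\Pi\subset B$ be a set of representatives of the irreducible factors of $q$ in $L[y]$. Every non-zero element of $R$ divides a non-zero element of $R\cap A_0$, because $R$ is algebraic over $R\cap A_0$. So we can fix a non-constant $r\in R\cap A_0$ such that, for every vertical $E$,
\begin{equation}\label{eq:r}
\ord_Er\ \ge\ \max\{\ord_Ez_i,\ \ord_E\pi,\ \ord_E(q\omega),\ -\ord_E\omega\}\qquad(\text{all }i,\text{ all }\pi\in\Pi).
\end{equation}
For $w\in\D$ put $|w|=w(r)+1$. Each $z_i$ divides $r$, so $w(z_i)\le w(r)$. For $p\in B$ the form $p'q\omega=dz\wedge dp\wedge ds$ has no poles, and therefore
\begin{equation}\label{eq:rp}
rp'\in B\quad\text{for all }p\in B.
\end{equation}

\section{Walls in the space of degree functions}\label{sec:walls}

For $w\in\D$ put
\[\eta(w)=\inf_{p\in B\setminus R}\frac{w(p)}{\deg p},\qquad\theta(w)=\inf_{f\in A\setminus B}\frac{w(f)}{\deg_\partial f}.\]
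Both functions are $J$-invariant. They are positive, because $\deg p\le\deg_\delta p$ and both $\deg_\delta$ and $\deg_\partial$ are bounded by a multiple of $w$. The logarithms of $\eta(w)$, $\theta(w)$ and $|w|$ are $1$-Lipschitz on $\D$.

Fix an integer $a\ge2$, to be specified in Section~\ref{sec:auto}, and put
\[M=4a+2(n+2m+2+C_0),\qquad b=4M.\]
Extend $\deg$ to an algebraic closure of $L(y)$ so that $-\deg$ remains a valuation, and write $\deg^+=\max(\deg,0)$. The \emph{roots} of $f\in A\setminus B$ are its roots as a polynomial in $t$ over $L(y)$, counted with multiplicities.

\begin{definition}
An element $f\in A\setminus B$ is \emph{$w$-small} if $w(f)<2a\,\eta(w)\deg_\partial f$. It is \emph{centered at} $\sigma\in L[y]$ if more than half of its roots $\rho$ satisfy $\deg(\rho-\sigma)\le b$. We put
\begin{align*}
\N&=\{w\in\D\ :\ |w|<\eta(w),\ \ a<\theta(w)/\eta(w)<a+1\},\\
\N_\sigma&=\{w\in\N\ :\ \text{some $w$-small element is centered at }\sigma\}.
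\end{align*}
\end{definition}

These sets are open in $\D$. By the definitions,
\begin{equation}\label{eq:gap}
w(f)\ge\eta(w)\qquad\text{for all }w\in\N,\ f\in A\setminus R.
\end{equation}
The goal of this section is the next proposition. Part (1) controls how the translates of the sets $\N_\sigma$ meet. Part (2) will show that, if $\sigma$ has many poles, then $\N_\sigma$ stays away from the locus $|w|=\eta(w)$. A path can then leave $\N_\sigma$ only through $\theta/\eta=a$ or $\theta/\eta=a+1$, which is why we call it a wall.

\begin{proposition}\label{prop:walls}
\begin{enumerate}[(1)]
\item Let $\sigma,\varsigma\in L[y]$ and $h\in G$. If $\N_\varsigma\cap h\N_\sigma\neq\emptyset$, then $h\in J$ and, in the notation of \eqref{eq:J}, $\deg(\gamma\varsigma+\tau-h(\sigma))\le b$.
\item Let $\sigma=F/P^2$, where $F\in B$, $\deg F\ge6b$ and $P\in R\setminus0$. Assume that each component $E$ of $\dv P$ is good and satisfies $\ord_E\lc(F)=0$. Then $w(P)\le M\eta(w)$ for all $w\in\N_\sigma$.
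\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:cov}
Let $f^{(1)},\dots,f^{(l)}\in A\setminus0$. Let $p\ne0$ be a $\K$-linear combination of products $\partial^{i_1}f^{(1)}\cdots\partial^{i_l}f^{(l)}$ with $i_1+\dots+i_l=\kappa$. Then $p\,\omega^\kappa$ is regular, and for $w\in\N$
\[w(p\,\omega^\kappa)\le w(f^{(1)})+\dots+w(f^{(l)})+\kappa n\,\eta(w).\]
\end{lemma}
\begin{proof}
For regularity it suffices to show that $\ord_E(\partial^if)+i\ord_E\omega\ge0$ for $f\in A$ and every prime divisor $E$. This is clear if $\ord_E\omega\ge0$, so let $\ord_E\omega<0$. Write $\omega=c\,\omega_E$, where $\omega_E$ generates the canonical sheaf at the generic point of $E$. By \eqref{eq:jac} with $p=y$, the derivation $\xi=c\partial$ preserves the local ring of $E$. So $q=\xi(s)/c$ vanishes on $E$. Write $q=u\varpi^k$ with a unit $u$, a uniformizer $\varpi$ and $k>0$. Since $\xi q=0$, the function $k\,\xi(\varpi)/\varpi=-\xi(u)/u$ is regular along $E$. Hence $\xi$ does not decrease $\ord_E$ on $\K(X)$. So each application of $\partial$ increases $\ord_E$ by at least $-\ord_E\omega$, as required.

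For a place $\nu$ let $\nu(\partial)$ be the supremum of $\nu(\partial f)-\nu(f)$ over all $f\in\K(X)$ with $\partial f\ne0$. By \eqref{eq:wedge} and \eqref{eq:jac}, for every $u\in L[y]\setminus L$,
\[\nu(\partial)+\nu(\omega)\le\sum_i\nu(z_i)+\nu(u)-\nu(u').\]
In particular $\nu(\partial)$ is finite. Defining $w(\partial)$ by linearity, we get
\[w(\partial)+w(\omega)\le(n-2)w(r)+w(u)-w(u').\]
Take $u\in B$ of degree $k\ge1$ and add these inequalities for $u,u',\dots,u^{(k-1)}$. By \eqref{eq:rp}, $w(u^{(k)})\ge-kw(r)$. Hence $w(\partial)+w(\omega)\le(n-1)w(r)+w(u)/k$. Taking the infimum over $u$ and using $w(r)<\eta(w)$, we obtain $w(\partial)+w(\omega)\le n\eta(w)$. It remains to note that $\nu(p)\le\sum_i\nu(f^{(i)})+\kappa\nu(\partial)$ for every place $\nu$.
\end{proof}

\begin{lemma}\label{lem:deg}
Let $w\in\N$ and $p\in B\setminus0$. If $p\,\omega^\kappa$ is regular, then
\[\deg p\le\frac{w(p\,\omega^\kappa)}{\eta(w)}+\kappa(2m+1+C_0).\]
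\end{lemma}
\begin{proof}
Write $p=p_1\prod_{\pi\in\Pi}\pi^{k_\pi}$ in $L[y]$, where $k_\pi=\min(\mult_\pi p,\ \kappa\mult_\pi q)$. Then $\deg p_1\ge\deg p-\kappa m$ and $\sum k_\pi\le\kappa m$. By \eqref{eq:r}, $r^{\kappa m}p_1$ has no vertical poles, so it lies in $B$.

We claim that $\Omega=r^\kappa p\,\omega^\kappa/p_1=(r\omega)^\kappa\prod\pi^{k_\pi}$ is regular. It has no vertical poles by \eqref{eq:r}. Let $E$ be horizontal. If $q$ does not vanish on $E$, then $\omega$ is regular along $E$, and so is $\Omega$. Otherwise exactly one $\pi\in\Pi$ vanishes on $E$, and polynomials coprime to $\pi$ are units along $E$. If $k_\pi=\kappa\mult_\pi q$, then $\ord_E\Omega=\kappa\ord_E(q\omega)\ge0$. If $k_\pi=\mult_\pi p$, then $\ord_E\Omega=\ord_E(p\,\omega^\kappa)\ge0$. This proves the claim.

By the definition of $\eta$ and Lemma~\ref{lem:D}(1) for $\Omega$,
\[\eta(w)\deg p_1\le w(r^{\kappa m}p_1)\le w(p\,\omega^\kappa)+\kappa(m+1)w(r)+\kappa C_0.\]
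The lemma follows, since $w(r)+1<\eta(w)$.
\end{proof}

\begin{lemma}\label{lem:roots}
Let $w\in\N_\sigma$, and let $f=f_j\prod_{i=1}^j(t-\rho_i)$ be any $w$-small element. Then $f$ is centered at $\sigma$, and
\[\deg f_j+\sum_i\deg^+(\rho_i-\sigma)\le2bj.\]
\end{lemma}
\begin{proof}
Let $\hat f=\hat f_l\prod_{k=1}^l(t-\hat\rho_k)$ be a $w$-small element centered at $\sigma$. With new variables $T,U$, consider the resultant
\[\operatorname{Res}_T\big(f(t+T),\ \hat f(t+T+U)\big)=f_j^{\,l}\hat f_l^{\,j}\prod_{i,k}(U+\rho_i-\hat\rho_k)=\sum_{c=0}^{jl}p_cU^c.\]
We have $f(t+T)=\sum\partial^if\cdot T^i/i!$ and $\hat f(t+T+U)=\sum\partial^{i+k}\hat f\cdot T^iU^k/(i!k!)$. The resultant of polynomials of degrees $j$ and $l$ is bihomogeneous of bidegree $(l,j)$ and isobaric of weight $jl$ in their coefficients. So $p_c$ is a linear combination of products of $l$ derivatives of $f$ and $j$ derivatives of $\hat f$, of total order $\kappa=jl+c\le2jl$. In particular, $p_c\in A\cap L(y)=B$. Since $lw(f)+jw(\hat f)<4ajl\,\eta(w)$, Lemmas~\ref{lem:cov} and~\ref{lem:deg} give $\deg p_c\le Mjl$ for all $c$. By Gauss's lemma for the valuation $-\deg$, this means that
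\begin{equation}\label{eq:res}
l\deg f_j+j\deg\hat f_l+\sum_{i,k}\deg^+(\rho_i-\hat\rho_k)\le Mjl.
\end{equation}
All terms on the left are non-negative.

Let $S$ be the set of $k$ with $\deg(\hat\rho_k-\sigma)\le b$, so $|S|>l/2$. If $\deg(\rho_i-\sigma)>b$ and $k\in S$, then $\deg(\rho_i-\hat\rho_k)>b$. If there were at least $j/2$ such indices $i$, the sum in \eqref{eq:res} would exceed $bjl/4=Mjl$. So $f$ is centered at $\sigma$. Finally, $\deg^+(\rho_i-\sigma)\le\deg^+(\rho_i-\hat\rho_k)+b$ for $k\in S$. Averaging over $S$ and using \eqref{eq:res}, we get $\deg f_j+\sum_i\deg^+(\rho_i-\sigma)\le(2M+b)j\le2bj$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:walls}]
(1) Let $w\in\N_\varsigma$ and $\hat w=h^{-1}w\in\N_\sigma$. To prove that $h\in J$ we may assume, by symmetry, that $\eta(\hat w)\le\eta(w)$. Then $w(hz_i)=\hat w(z_i)<\eta(\hat w)\le\eta(w)$, so $hz_i\in R$ by \eqref{eq:gap}. The rings $R$ and $hR$ are algebraically closed in $A$ and have the same transcendence degree. Hence $hR=R$.

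Suppose that $h(y)\notin B$. For $p\in B\setminus R$ the element $hp$ is a polynomial of degree $\deg p$ in $h(y)$ over $L$, so $\deg_\partial(hp)\ge\deg p$. Hence $\theta(w)\le w(hp)/\deg p=\hat w(p)/\deg p$. This gives $\theta(w)\le\eta(\hat w)\le\eta(w)$, which contradicts $w\in\N$. So $h(y)\in B$. Then $hB\subset B$, and $hB=B$ by the same argument as for $R$. Thus $h\in J$.

Let $f$ be a $\hat w$-small element centered at $\sigma$. The degrees $\deg(\rho-\sigma)$, for the roots $\rho$ of $f$, are read off from the Newton polygon of $f(t+\sigma)$. Since $h$ preserves $\deg$ on $L(y)$, more than half of the roots $\rho$ of $hf$ satisfy $\deg(\gamma\rho+\tau-h(\sigma))\le b$. On the other hand, $hf$ is $w$-small, so it is centered at $\varsigma$ by Lemma~\ref{lem:roots}. Hence one of these roots also satisfies $\deg(\rho-\varsigma)\le b$. As $\deg\gamma=0$, the claim follows.

(2) Let $f$ be $w$-small, of degree $j$ in $t$. By \eqref{eq:coeff}, $S(y,t)=q^jf$ is a polynomial in $y,t$ over $L$. By Lemma~\ref{lem:roots} and Gauss's lemma, the degree of $S(y,t+\sigma)$ in $y$ is at most $mj+2bj\le3bj$.

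Let $E$ be a component of $\dv P$. Extend $\ord_E$ from $L(y)$ to its algebraic closure, and let $\mu$ be the number of roots $\rho$ of $f$ with $\ord_E(P^2\rho)>0$. Choose $c\in L^\times$ such that the coefficients of $S_1(y,T)=c\,S(y,T/P^2)\in L[y,T]$ have minimal order $0$ along $E$. Denote reduction of coefficients modulo $E$ by a bar. By Lemma~\ref{lem:good}(1) and the Newton polygon, $\bar S_1\ne0$ is divisible by $T^\mu$. Also, $\bar F$ is defined and has the same degree as $F$. So $\bar S_1(y,T+\bar F)$ is a non-zero multiple of $(T+\bar F)^\mu$. It is the reduction of $c\,S(y,T/P^2+\sigma)$, whose degree in $y$ is at most $3bj$. Hence $\mu\deg F\le3bj$, and $\mu\le j/2$.

Thus at least $j/2$ roots satisfy $\ord_E\rho\le-2\ord_EP$. By \eqref{eq:coeff} the coefficients $f_i$ are regular along $E$. Gauss's lemma gives
\[0\le\min_i\ord_Ef_i=\ord_Ef_j+\sum_\rho\min(\ord_E\rho,0)\le\ord_Ef_j-j\ord_EP.\]
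The form $f_j\omega^j$ is regular by Lemma~\ref{lem:cov}, and $\ord_E\omega=0$ for every component $E$ of $\dv P$. So $f_j\omega^j/P^j$ is regular. By Lemmas~\ref{lem:D}(1) and~\ref{lem:cov},
\[j\,w(P)\le w(f_j\omega^j)+jC_0\le j(2a+n+C_0)\,\eta(w)\le jM\eta(w).\qedhere\]
\end{proof}

\section{Automorphisms that cross one wall}\label{sec:auto}

Let $I\subset\K$ be a set of representatives of $\K/\{\pm1\}$, and let $V\subset\Aut(X)$ be an algebraic subset. In this section we prove the following.

\begin{proposition}\label{prop:cross}
There are elements $g_\lambda\in\Aut^\circ(X)$, $\lambda\in I$, and a homomorphism $\Phi$ from $G$ to the free group with basis $(x_\lambda)_{\lambda\in I}$ such that $\Phi(g_\lambda)=x_\lambda$ and $V\subset\ker\Phi$.
\end{proposition}

\subsection{Choice of the parameters}\label{ss:choice}
The choices are made in the following order.

\emph{The integer $a$.} Fix a finite set $\Gamma\subset A\setminus0$ that generates $A$ and contains $y$, $s$ and generators of $A_0$. Choose an integer $a_0\ge1$ that bounds from above $w_0(y)$ and all $\deg_\delta f$ and $\deg_\partial(\delta^if)$ with $f\in\Gamma$, $i\ge0$. Put $a=2a_0+2$. This determines $M$ and $b$.

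\emph{The polynomials $F_\lambda$ and $H_\lambda$.} The conductor $\mathfrak c=\{c\in A\mid cA\subset A_0\}$ is a non-zero $\partial_0$-stable ideal of $A$. So it contains a non-zero element $p_0\in B$. Take an integer $d\ge\max(6b,\deg p_0+4)$. Subtract from $y^d+y^{d-2}$ and from $y^{d-3}$ their remainders modulo $p_0$, and clear denominators. We obtain $r_1\in R\setminus0$ and elements
\[F_\lambda=r_1\big(y^d+y^{d-2}+\lambda y^{d-3}+\text{terms of lower degree}\big)\in B\cap\mathfrak c,\qquad\lambda\in I.\]
The derivations $F_\lambda\partial$ preserve $A_0$.

Write $\delta=u\,\partial/\partial y+v\,\partial/\partial t$ with $u=\sum u_it^i$ and $v=\sum v_it^i$ in $L(y)[t]$. Put $e=\max(\deg_\partial u,\deg_\partial v-1)$. Since $u=\delta y\notin B$, we have $e\ge1$. Let
\[H_\lambda=(-F_\lambda)^e\,(u_eF_\lambda'-v_{e+1}F_\lambda).\]
The coefficients $u_e$ and $v_{e+1}$ are not both zero, and the leading terms in the last factor cancel for at most one value of $d$. So we can fix $d$ so large that $\deg H_\lambda>d$ and the leading term of $H_\lambda$ does not depend on $\lambda$.

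For $\sigma\in L[y]$ let $\varphi_\sigma=\exp(-\sigma\partial)$. This automorphism of $LA$ fixes $L[y]$ and sends $t$ to $t-\sigma$. The derivation $\varphi_\sigma\delta\varphi_\sigma^{-1}$ sends $y$ to $u(t-\sigma)$ and $t$ to $v(t-\sigma)+\sigma'u(t-\sigma)$. Hence, for $c\in L$,
\begin{equation}\label{eq:conj}
\varphi_{cF_\lambda}\,\delta\,\varphi_{cF_\lambda}^{-1}=\sum_{i=0}^{e+1}c^i\delta_i,\qquad\delta_i=\frac{(-\ad F_\lambda\partial)^i\delta}{i!},\qquad\delta_{e+1}=H_\lambda\partial.
\end{equation}
All $\delta_i$ preserve $A_0$ and $A$. In particular, $H_\lambda\in L[y]$ by Lemma~\ref{lem:coord}(2).

\emph{The function $P$.} The elements $h^{-1}f$, where $h\in V\cup\{\mathrm{id}\}$ and $f\in\Gamma\cap A_0$, span a finite-dimensional space. So the numbers $w_0(h^{-1}f)$ are bounded from above. Fix a number $\Lambda$ larger than all of them and larger than $2$, $a_0$ and $w_0(r)$. Take an integer $N>\max(|\Sigma|,\,N_0+2M\Lambda)$ and put
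\[P=\prod_{i=1}^N(r-c_i)\in R\cap A_0,\]
where $c_1,\dots,c_N\in\K$ are distinct and general. Then $\dv P$ has at least $N$ components, all of them are good, and $r_1$ and $\lc(H_\lambda)$ are units along them. Finally, put
\[\sigma_\lambda=\frac{F_\lambda}{P^2},\qquad\sigma_\lambda^*=\sigma_\lambda+\frac{H_\lambda}{P},\qquad\chi=\exp(P^{2e+1}\delta),\qquad g_\lambda=\varphi_{\sigma_\lambda^*}\circ\chi\circ\varphi_{\sigma_\lambda}^{-1}.\]
A priori $g_\lambda$ is only an $L$-automorphism of $LA$.

\begin{lemma}\label{lem:regular}
The automorphism $g_\lambda$ preserves $A_0$ and belongs to $\Aut^\circ(X)$.
\end{lemma}
\begin{proof}
By \eqref{eq:conj},
\[\xi:=P^{2e+1}\varphi_{\sigma_\lambda}\delta\varphi_{\sigma_\lambda}^{-1}=\zeta+\sum_{i=0}^eP^{2(e-i)+1}\delta_i,\qquad\text{where }\zeta=P^{-1}H_\lambda\partial.\]
Both $\xi$ and $\zeta$ are locally nilpotent on $LA$. Let $g(x)=\exp(-x\zeta)\exp(x\xi)$, so that $g(0)=\mathrm{id}$ and $g(1)=g_\lambda$. Then $\frac{d}{dx}g(x)=D(x)g(x)$, where
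\[D(x)=\exp(-x\ad\zeta)(\xi-\zeta)=\sum_{i=0}^e\sum_{l\ge0}\frac{(-x)^l}{l!}P^{2(e-i)+1-l}(\ad\delta_{e+1})^l\delta_i.\]
On $L(y)[t]$ the derivation $\delta$ raises the degree in $t$ by at most $e$, while $F_\lambda\partial$ and $\delta_{e+1}$ lower it. So $(\ad\delta_{e+1})^l\delta_i$ raises it by at most $e-i-l$. A derivation that lowers this degree by at least $2$ is zero. Hence only the terms with $l\le e-i+1$ occur, and in them the exponent of $P$ is non-negative. So the coefficients of $D(x)$ preserve $A_0$.

By the differential equation, the coefficients of the power series $g(x)$ and $g(x)^{-1}$ are non-commutative polynomials in those of $D(x)$. So $g(x)^{\pm1}$ maps $A_0$ into $A_0[x]$. Thus $g(x)$ is an algebraic family of automorphisms of $X$ over $\A^1$, which joins the identity to $g_\lambda$.
\end{proof}

\begin{example}
For $X=\A^n$ with coordinates $z_1,\dots,z_{n-2},y,t$, take $\partial=\partial/\partial t$, $\delta=t\,\partial/\partial y$, $r=z_1\cdots z_{n-2}$ and $F=y^d+y^{d-2}+\lambda y^{d-3}$. Then $e=1$, and $g_\lambda$ is given by
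\[y\mapsto y_1=y+P^3t-PF+P^2FF',\qquad t\mapsto t+\frac{F(y_1)-F+PFF'}{P^2}.\]
Plane automorphisms of this shape over a ring generalize the Nagata automorphism, cf.~\cite{EV}.
\end{example}

\subsection{The homomorphism}
Write $\N_\lambda=\N_{\sigma_\lambda}$, and let $\W$ be the union of the walls $h\N_\lambda$ over all $h\in G$ and $\lambda\in I$. By Proposition~\ref{prop:walls}(2), Lemma~\ref{lem:D}(3) and the choice of $N$,
\begin{equation}\label{eq:thin}
\Lambda\,|w|\le\eta(w)\qquad\text{for all }w\in\N_\lambda.
\end{equation}
Together with \eqref{eq:gap} this gives
\begin{equation}\label{eq:big}
w(f)\ge\Lambda\qquad\text{for all }w\in h\N_\lambda,\ f\in A\setminus hR.
\end{equation}

\begin{lemma}\label{lem:disjoint}
Let $\lambda,\mu\in I$ and $h\in G$. Then $\N_{\sigma_\mu^*}\cap h\N_\lambda=\emptyset$. If $\N_\mu\cap h\N_\lambda\ne\emptyset$, then $h\in J$ and $\mu=\lambda$.
\end{lemma}
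\begin{proof}
Suppose that $\N_\varsigma\cap h\N_\lambda\neq\emptyset$, where $\varsigma$ is $\sigma^*_\mu$ or $\sigma_\mu$. By Proposition~\ref{prop:walls}(1), $h\in J$ and $\deg(\gamma\varsigma+\tau-h(\sigma_\lambda))\le b$. Since $N>|\Sigma|$, there is a component $E$ of $\dv P$ such that $h^{-1}E$ is good. By Lemma~\ref{lem:good}(2), the coefficient of $y^i$ in $\gamma\varsigma-h(\sigma_\lambda)$ is regular along $E$ for every $i>b$.

Let $\varsigma=\sigma_\mu^*$. Since $\deg H_\mu>d$, the leading coefficient of this polynomial is $\gamma\lc(H_\mu)/P$. It has a pole along $E$, because $\ord_E\gamma\le0$. This is a contradiction.

Let $\varsigma=\sigma_\mu$. Up to terms of degree at most $d-4$,
\begin{align*}
\gamma\sigma_\mu&=c\,(y^d+y^{d-2}+\mu y^{d-3}),\\
h(\sigma_\lambda)&=\hat c\,\big((\alpha y+\beta)^d+(\alpha y+\beta)^{d-2}+\lambda(\alpha y+\beta)^{d-3}\big),
\end{align*}
where $\hat c\in L^\times$ and $c=\gamma r_1/P^2$ has a pole along $E$. As $d-3>b$, after division by $c$ the four top coefficients of these polynomials agree modulo $E$. Recall that $\alpha$ is a unit and $\beta$ is regular along $E$. We get successively $\hat c\alpha^d/c\equiv1$, $\beta\equiv0$, $\alpha^2\equiv1$ and $\mu\equiv\lambda\alpha^{-3}$. So $\mu=\pm\lambda$, and hence $\mu=\lambda$.
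\end{proof}

For $\lambda\in I$ let $Y_\lambda$ be the circle obtained from the interval $[a,a+1]$ by identifying its ends. Let $Y$ be the wedge of these circles at that point $o$, with the path metric. Its universal cover is a metric tree, and $\pi_1(Y,o)$ is free on the classes $x_\lambda$ of the circles, oriented from $a$ to $a+1$. Define $\psi\colon\D\to Y$ by
\[\psi(w)=\begin{cases}\theta(h^{-1}w)/\eta(h^{-1}w)\in Y_\lambda&\text{if }w\in h\N_\lambda,\\ o&\text{if }w\notin\W.\end{cases}\]

\begin{lemma}\label{lem:psi}
The map $\psi$ is well defined, $G$-invariant and continuous.
\end{lemma}
\begin{proof}
It is well defined by Lemma~\ref{lem:disjoint} and the $J$-invariance of $\theta$ and $\eta$. Invariance is clear, and so is continuity on the open set $\W$.

Let $w\notin\W$, and suppose that $w_k\to w$ while $\psi(w_k)$ stays at distance at least $\varepsilon>0$ from $o$. Write $w_k=h_k\hat w_k$ with $\hat w_k\in\N_{\lambda_k}$. At $\hat w_k$ the ratio $\theta/\eta$ lies in $[a+\varepsilon,a+1-\varepsilon]$, and $2|\hat w_k|\le\eta(\hat w_k)$ by \eqref{eq:thin}. Choose $f^{(k)}\in A\setminus B$ with $\hat w_k(f^{(k)})<(a+1)\eta(\hat w_k)\deg_\partial f^{(k)}$. It is centered at $\sigma_{\lambda_k}$ by Lemma~\ref{lem:roots}. Now $\dist(\hat w_k,h_k^{-1}w)\to0$ and $a+1<2a$. So for large $k$ we have $h_k^{-1}w\in\N$, and $f^{(k)}$ is $h_k^{-1}w$-small. Then $w\in\W$, a contradiction.
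\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cross}]
Let $g\in V\cup\{\mathrm{id}\}$, and let $w$ lie on the segment from $w_0$ to $gw_0$. Then $w(f)<\Lambda$ for all $f\in\Gamma\cap A_0$. No ring $hR$ contains all these $f$, so $w\notin\W$ by \eqref{eq:big}. In particular, $\psi(w_0)=o$.

For $g\in G$ let $\Phi(g)\in\pi_1(Y,o)$ be the class of the image under $\psi$ of a path from $w_0$ to $gw_0$. Since $\D$ is contractible and $\psi$ is invariant, $\Phi$ is a well-defined homomorphism. We have just seen that $V\subset\ker\Phi$.

It remains to compute $\Phi(g_\lambda)$. Fix $\lambda$, and write $g=g_\lambda$, $\sigma=\sigma_\lambda$, $\sigma^*=\sigma^*_\lambda$, $\nu_1=\deg_\partial$ and $\nu_2=\deg_\delta$. If $\varphi$ is an $L$-automorphism of $LA$, then suitable $R$-multiples of $\varphi\partial\varphi^{-1}$ and $\varphi\delta\varphi^{-1}$ are LNDs of $A$. So the places $\varphi\nu_1$ and $\varphi\nu_2$ may be used in elements of $\D$. They vanish on $L^\times$. Take a real number $T$, large compared with all previous choices, and for $\varsigma\in\{\sigma,\sigma^*\}$ put
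\[w_\varsigma(x)=w_0+T\nu_1+x\,\varphi_\varsigma\nu_2,\qquad0\le x\le T.\]
Since $\varphi_\varsigma\nu_1=\nu_1$ and $\chi\nu_2=\nu_2$, we have
\[w_{\sigma^*}(T)=w_0+T\varphi_{\sigma^*}(\nu_1+\nu_2),\qquad gw_\sigma(T)=gw_0+T\varphi_{\sigma^*}(\chi\nu_1+\nu_2).\]
We join $w_0$ to $gw_0$ by five segments:
\[w_0\ \to\ w_0+T\nu_1\ \to\ w_{\sigma^*}(T)\ \to\ gw_\sigma(T)\ \to\ g(w_0+T\nu_1)\ \to\ gw_0.\]
By the invariance of $\psi$ it suffices to study the first segment, the third segment, and the two paths $w_\varsigma$. Below, $C$ denotes constants that do not depend on $T$.

\emph{Step 1: which walls can occur.} Every point of these four paths has the form $w=\hat w+\nu$. Here $\hat w$ lies on the segment from $w_0$ to $gw_0$, and $\nu$ is a non-negative combination of places $\deg_\xi$ with $\xi(R)=0$. As $g$ fixes $R$ pointwise, $w=w_0$ on $R\setminus0$.

Suppose that $w\in h\N_\mu$. Since $w(z_i)\le w_0(r)<\Lambda$, we get $z_i\in hR$ from \eqref{eq:big}. So $hR=R$. For $p\in B\setminus R$ we then have $w(hp)\ge\nu(hp)=\nu(h(y))\deg p$. Therefore
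\begin{equation}\label{eq:bounds}
\eta(h^{-1}w)\ge\max\big(1,\nu(h(y))\big),\qquad\theta(h^{-1}w)\le w(f)\quad\text{for all }f\in A\setminus hB.
\end{equation}
On the first segment $w(y)=w_0(y)<\Lambda$ and $y\notin R=hR$, which contradicts \eqref{eq:big}. So this segment misses $\W$.

\emph{Step 2: the third segment misses $\W$.} Here $\nu=T\varphi_{\sigma^*}\big(\nu_2+(1-x)\nu_1+x\chi\nu_1\big)$ with $0\le x\le1$. An element of $LA\setminus L$ killed by $\delta$ is fixed by $\chi$ and is not killed by $\partial$. Hence $\nu\ge T$ on $LA\setminus L$. If $w\in h\N_\mu$, then $\eta(h^{-1}w)\ge T$ by \eqref{eq:bounds}.

The set $\varphi_{\sigma^*}(\Gamma)$ generates $LA$ over $L$. Multiply its elements by a fixed element of $R\setminus0$ so that they lie in $A$. One of the resulting elements, say $f$, is not in $hB$. By the choice of $a_0$ we have $w(f)\le C+2a_0T$. So $\theta/\eta\le2a_0+C/T<a$ at $h^{-1}w$, a contradiction.

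\emph{Step 3: if $w=w_\varsigma(x)$ lies in $h\N_\mu$, then $h\in J$.} Otherwise $hB\ne B$. Since $hR=R$, this implies $y\notin hB$ and $h(y)\notin B$. By \eqref{eq:bounds}, $\theta(h^{-1}w)\le w(y)\le a_0(1+T)$ and $\eta(h^{-1}w)\ge T$. Again $\theta/\eta<a$ at $h^{-1}w$, a contradiction. In particular, $w_\varsigma(x)$ can lie in $\W$ only if $a<\theta/\eta<a+1$ at $w_\varsigma(x)$ itself.

\emph{Step 4: the paths $w_\varsigma$.} Choose $r_2\in R\setminus0$ such that $f_\varsigma=r_2\varphi_\varsigma(s)=r_2q(t-\varsigma)$ lies in $A$. For $w=w_\varsigma(x)$ we have
\[x\le\eta(w)\le w(y)\le a_0(1+x),\qquad T\le\theta(w)\le w(f_\varsigma)\le C+T+a_0x.\]
Since $T$ is large, $\theta/\eta>a+1$ at $x=0$ and $\theta/\eta<a$ at $x=T$. Suppose that $a<\theta/\eta<a+1$ at $w$. Then $\eta(w)>T/(a+1)$, so $\eta(w)$ exceeds both $C$ and $|w|=|w_0|$. Hence $w\in\N$, and
\[w(f_\varsigma)<(1+(a+1)+a_0)\,\eta(w)\le2a\,\eta(w).\]
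Thus $f_\varsigma$ is $w$-small. Its only root is $\varsigma$, so $w\in\N_\varsigma$.

For $\varsigma=\sigma^*$, Step 3 and Lemma~\ref{lem:disjoint} now show that the path $w_{\sigma^*}$ misses $\W$. For $\varsigma=\sigma$, the map $\psi$ equals $\theta/\eta\in Y_\lambda$ wherever this ratio lies in $(a,a+1)$, and it equals $o$ elsewhere on the path. So the reversed path $w_\sigma$ is mapped to a loop of class $x_\lambda$. Thus the fourth segment contributes $x_\lambda$ and the other four are mapped to $o$. Hence $\Phi(g_\lambda)=x_\lambda$.
\end{proof}

\section{Conclusion}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $g_\lambda$ and $\Phi$ from Proposition~\ref{prop:cross}. Since the $g_\lambda$ are mapped to a free basis, they freely generate a subgroup $\F\subset\Aut^\circ(X)$ of rank $|I|=|\K|$. Identifying $x_\lambda$ with $g_\lambda$, we get a retraction $\Aut(X)\to\F$ that kills $V$.

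An algebraic subgroup of $\Aut(X)$ is affine. Its neutral component has finite index and is generated by copies of $\G_a$ and $\G_m$, which are divisible. A free group has no non-trivial divisible or finite subgroups. So every algebraic element lies in $\ker\Phi$.
\end{proof}

In terms of group actions and cylinders, Theorem~\ref{main} has the following form.

\begin{theorem}\label{th:geom}
Let $n\ge3$. The conclusion of Theorem~\ref{main} holds in each of the following cases:
\begin{enumerate}[(i)]
\item $X$ has two non-equivalent commuting $\G_a$-actions;
\item a principal open subset of $X$ is isomorphic to $Z\times\A^2$;
\item a unipotent algebraic group acts on $X$ with an orbit of dimension at least $2$;
\item a connected semisimple group of rank at least $2$ acts on $X$ with finite kernel.
\end{enumerate}
\end{theorem}
\begin{proof}
In case (i), the second LND restricts to a non-zero LND of the kernel of the first. So the common kernel has transcendence degree $n-2$, and \eqref{star} holds. We reduce the other cases to (i).

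(ii) Let $A_0[1/f]=\OO(Z)[x_1,x_2]$. Then $f\in\OO(Z)$, since $f$ is a unit. For large $k$ the derivations $f^k\partial/\partial x_1$ and $f^k\partial/\partial x_2$ are non-equivalent commuting LNDs of $A_0$.

(iii) We may assume that the action is faithful. Take a non-zero central element of the Lie algebra. If all non-zero elements were equivalent to it, then all orbits would have dimension at most $1$.

(iv) If a maximal unipotent subgroup is not abelian, then its Lie algebra contains two non-equivalent LNDs. A non-zero central element is not equivalent to one of them. Otherwise the Lie algebra of the group contains $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$. A root vector of the first summand commutes with two opposite root vectors of the second. These two do not commute, so it is not equivalent to one of them.
\end{proof}

\begin{example}
Case (iv) covers the underlying variety of every non-solvable connected linear algebraic group, for instance $\mathrm{SL}_2$: use left and right translations by a semisimple subgroup. It also covers smooth affine quadrics of dimension at least $3$. Case (ii) covers the Koras--Russell cubic $\{x+x^2y+z^2+t^3=0\}\subset\A^4$ and every product $Y\times\A^2$ with $\dim Y\ge1$.
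\end{example}

\begin{proof}[Proof of Theorem~\ref{equiv}]
By \cite{Per}, condition (1) implies (2) and (3). If (2) holds, then all elements of $\Aut_{\alg}(X)$ are algebraic, and (1) follows from \cite[Theorem 1.3]{PR}. Condition (3) implies (4) trivially, and it implies (5) because $\Aut_{\alg}(X)$ is generated by divisible subgroups. By Theorem~\ref{main}, it remains to check \eqref{star} when $\U(X)$ is not abelian, that is, when $X$ has two non-equivalent $\G_a$-actions.

The ring of their common invariants has transcendence degree at most $n-2$ and contains $\ML(X)$. This settles the case $\trdeg\ML(X)\ge n-2$.

Let $X=Y\times\A^1$. If $Y$ had no non-trivial $\G_a$-action, then $\ML(X)=\OO(Y)$ by a theorem of \name{Crachiola} and \name{Makar-Limanov} \cite{CML}, and all $\G_a$-actions on $X$ would be equivalent. So $Y$ has such an action, and we are in case (i) of Theorem~\ref{th:geom}.

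Let $X$ be toric. If its cone has at most one ray, then $X$ is a torus or the product of a torus with $\A^1$, and $\U(X)$ is abelian. So there are two rays that span a two-dimensional face. Each ray gives a homogeneous LND whose kernel is the algebra of the dual facet of the weight cone, see \cite[Section 2]{Li}. The two facets meet in a face of dimension $n-2$, which gives \eqref{star}.
\end{proof}

\end{document}
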